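\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\osc}{\operatorname{osc}}

\title{An h-principle for smooth solutions to Klein-Gordon-Maxwell and
Yang-Mills equations in the (3+1) Minkowski spacetime}
\author{Claude}
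\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which fields are limits of smooth solutions to the
Yang-Mills-Higgs equations without potential in Minkowski spacetime. Assume that
the system contains no decoupled free field, as is the case for
Klein-Gordon-Maxwell and for Yang-Mills with a semisimple group. Then every
smooth pair $(A,\Phi)$, subject to no equation at all, is a limit of global
smooth solutions of finite energy. The convergence holds on compact sets in the
H\"older space $C^{1/2}$, and even in the Besov spaces $B^{1/2}_{\infty,q}$ with
$q>2$. This is sharp, since for $q\leq2$ the limits are solutions. At the
threshold we prove the analogs of both conjectures of Burnett. With no gauge
condition and no assumption on the form of the oscillations, the smooth H\"older
limits of sequences bounded in $H^{1/2}_{loc}$ solve a null-transport system.
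Conversely, every regular solution to this system is such a limit.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the limits of smooth solutions to the Yang-Mills-Higgs
(YMH) equations
\begin{equation}\label{YMH}
\begin{cases}
D^\mu F_{\mu\nu}=\Phi\wedge D_\nu\Phi,\\
D^\mu D_\mu\Phi=0,
\end{cases}
\end{equation}
on the Minkowski spacetime $\R^{3+1}$. The gauge group $G$ is compact and
connected, with Lie algebra $\g$. The potential $A$ is a $\g$-valued one-form,
with covariant derivative $D=\partial+A$ and curvature $F$. The field $\Phi$
takes its values in a finite-dimensional real orthogonal representation $V$ of
$G$, and the product $\wedge$ is recalled in Section \ref{s:gen}. For $G=U(1)$
and $V=\C$ we recover the Klein-Gordon-Maxwell (KGM) system, and for $V=0$ the
Yang-Mills equations.

Salvi \cite{Salvi} superposed finitely many waves of wavelength $\lambda$ and
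amplitude $\lambda^{1/2}$ on a KGM background. He proved that the resulting exact
solutions converge to a field which violates Maxwell's equation: the waves leave
behind a charge flux carried by null rays. He presents this backreaction as a
counterpart of Burnett's conjecture, whose purpose is to describe \emph{all} the
high-frequency limits of vacuum spacetimes. It is then natural to ask for all the
limits of solutions to \eqref{YMH}. The answer depends on the bounds that are
imposed:
\begin{itemize}
\item If one only asks for convergence in $C^{1/2}$, nothing remains of the
equations in the limit.
\item If the sequence is moreover bounded in $H^{1/2}_{loc}$, the backreaction
obeys a kinetic equation, as in Burnett's picture.
\end{itemize}
Here is a rough form of the first statement. Precise versions are given in
Section \ref{s:main}.

\begin{thm}\label{t:rough1}
Assume that \eqref{YMH} contains no decoupled free field. Then every smooth pair
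$(A,\Phi)$ is the limit, in $C^{1/2}$ on compact sets, of global smooth solutions
to \eqref{YMH} of finite energy. In $C^\beta$ with $\beta>1/2$, the only smooth
limits are the solutions.
\end{thm}

For instance, the global smooth $SU(2)$ Yang-Mills fields are dense among all
continuous connections for the locally uniform convergence. Holonomies pass to
uniform limits, so the Wilson loops of any connection, along any finite family of
loops, are approximated by those of exact solutions. One may also prescribe a
field which is zero in the past and arbitrary in the future. All this is false
for the vacuum Maxwell equations, which survive any limit in the sense of
distributions.

Theorem \ref{t:rough1} is an h-principle in the spirit of Nash \cite{Nash} and De
Lellis-Sz\'ekelyhidi \cite{DS}. In those works the flexible objects are solutions
of low regularity. Here they are smooth, and determined up to gauge by their
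Cauchy data.

The second statement involves the Yang-Mills-Higgs-null-transport (YMHn) system
\begin{equation}\label{YMHn}
\begin{cases}
D_\mu F^{\mu\nu}=\Phi\wedge D^\nu\Phi+\int_{S^2}k^\nu f(\cdot,d\omega),\\
D^\mu D_\mu\Phi=0,\\
k^\mu D_\mu f=0,\qquad k=(1,\omega),
\end{cases}
\end{equation}
where $f$ is a $\g$-valued density of charge on $\R^{3+1}\times S^2$.

\begin{thm}\label{t:rough2}
If solutions to \eqref{YMH} are bounded in $H^{1/2}_{loc}$ and converge in some
H\"older space to a smooth pair, then this pair solves \eqref{YMHn} for some
measure $f$. Conversely, in the absence of a free field, every regular solution
to \eqref{YMHn} is obtained in this way.
\end{thm}

\subsection{Generalities on YMH and YMHn}\label{s:gen}

The metric has signature $(-,+,+,+)$ and $\Box=\partial^\mu\partial_\mu$. We fix
invariant inner products on $\g$ and $V$, and let $\g$ act on $\V=\g\oplus V$, by
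the bracket on the first factor. The product $\wedge:\V\times\V\to\g$ is defined
by
\[
\langle X,P\wedge Q\rangle=\langle XP,Q\rangle,\qquad X\in\g.
\]
It is antisymmetric and equivariant, and $P\wedge Q=[P,Q]$ for $P,Q\in\g$. For
KGM, $\Phi\wedge\Psi=-\Im(\Phi\overline\Psi)$. Gauge transformations act by
$(A,\Phi)\mapsto(gAg^{-1}-dg\,g^{-1},g\Phi)$.

The absence of a decoupled free field means the following.
\begin{enumerate}[label=(H\arabic*)]
\item No nonzero $X\in\g$ acts trivially on $\V$. Equivalently, the products
$P\wedge Q$ span $\g$.
\item No nonzero vector of $V$ is fixed by $G$. Equivalently, the vectors $Xv$,
with $X\in\g$ and $v\in V$, span $V$.
\end{enumerate}
Both equivalences follow by taking orthogonal complements. These hypotheses hold
for KGM, for Yang-Mills with $G$ semisimple, and for
$SU(3)\times SU(2)\times U(1)$ with the Higgs doublet.

The last equation of \eqref{YMHn} says that charge is parallel along null lines.
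It is Wong's equation \cite{Wong} for particles whose momentum is too large to be
deflected.

\subsection{Null transport and backreaction}

Let $u=k_\mu x^\mu$. A wave
$\lambda^{1/2}(P\cos(u/\lambda)+Q\sin(u/\lambda))$ produces, through the
quadratic terms of \eqref{YMH}, the mean current $k\,P\wedge Q$. Its amplitudes
are parallel along $k$. This is the backreaction of \cite{Salvi}, with
$Q=iP$ in the abelian case.

At first sight such currents are very special. However, $P\wedge Q$ has no sign,
so that different directions can cancel each other. Take $G=U(1)$,
$\omega=(\cos\vartheta,\sin\vartheta,0)$ and $\zeta=e^{i\vartheta}$. The density
\[
f=2\Re\big[\zeta\,(t-\zeta(x^1-ix^2))^2\big]
\]
is constant along $k$, and the average of $kf$ over $\vartheta$ is
$t^2\partial_1$. This current appears from nothing at $t=0$. We prove in Section
\ref{s:rep} that, for any entire connection, \emph{every} entire conserved
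current has an exact representation of this type. This is the source of Theorem
\ref{t:rough1}.

\subsection{Comparison with Einstein equations and the Burnett conjecture}

Burnett \cite{Burnett} conjectured that high-frequency limits of vacuum
spacetimes solve the Einstein-massless Vlasov system, and asked whether the
converse holds. For the direct statement we refer to \cite{HL1,GT,LR,HL2}, for
the converse to \cite{HL0,LR,Touati}, and for a survey to \cite{HL3}. Theorem
\ref{t:rough2} is the analog of the two conjectures for gauge fields. The space
$H^{1/2}$ measures charge, and it plays the part of the energy bound on the
metric.

Theorem \ref{t:rough1} has no analog in Burnett's setting. There the backreaction
is an energy density, and its positivity \cite{GW} is a closed condition. For
gauge fields, the set of solutions to \eqref{YMHn} turns out to be dense.

\subsection{Outline of the paper}
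\begin{itemize}
\item Sections \ref{s:not} and \ref{s:main} contain the definitions, the results
and the steps of the proof.
\item Sections \ref{s:approx}, \ref{s:data} and \ref{s:exact} construct
approximate solutions, initial data and exact solutions.
\item Section \ref{s:back} approximates any pair by solutions to \eqref{YMHn}.
\item Section \ref{s:forward} studies arbitrary bounded sequences.
\item Section \ref{s:end} concludes, and Appendix \ref{s:app} proves two
technical lemmas.
\end{itemize}

\section{Notations and definitions}\label{s:not}

\subsection{General notations}

We write $\U=(A,\Phi)$ for a pair and $\bb=(a,\phi)$ for a perturbation. Given
$T>0$, we set $Z_R=[0,T]\times B_R$, where $B_R\subset\R^3$ is the open ball
centered at $0$. Multilinear operations are extended $\C$-linearly. Put
\[
\J_\nu(\U)=D^\mu F_{\mu\nu}-\Phi\wedge D_\nu\Phi,\qquad
\W(\U)=D^\mu D_\mu\Phi,\qquad \E=(\J,\W),
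\]
so that \eqref{YMH} reads $\E(\U)=0$. Every smooth pair satisfies
\begin{equation}\label{noether}
D^\nu\J_\nu(\U)=-\Phi\wedge\W(\U).
\end{equation}
We use two expansions of $\E$. The first is
\begin{equation}\label{schem}
\E(\U)=\Box\U-\big(d(\partial^\mu A_\mu),0\big)-\mathcal N(\U),
\end{equation}
where $\mathcal N(\U)$ is a sum of terms $\U\partial\U$ and $\U^3$ with constant
coefficients. The second is
\begin{equation}\label{expand}
\E(\U+\bb)=\E(\U)+\Lin\bb+\Q(\bb)+\mathcal R(\U,\bb),
\end{equation}
with, $D$ being the covariant derivative of $A$,
\begin{align*}
\Lin\bb&=\big(D^\mu D_\mu a_\nu-D_\nu D^\mu a_\mu-\Phi\wedge D_\nu\phi,\ \
D^\mu D_\mu\phi+(D^\mu a_\mu)\Phi\big)+\Lin_0\bb,\\
\Q(\bb)&=\big(\partial^\mu[a_\mu,a_\nu]+[a^\mu,\partial_\mu a_\nu-\partial_\nu a_\mu]
-\phi\wedge\partial_\nu\phi,\ \ \partial^\mu(a_\mu\phi)+a^\mu\partial_\mu\phi\big).
\end{align*}
Here $\Lin_0$ is a matrix of smooth functions. The remainder $\mathcal R$ is a
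polynomial without derivatives, at least quadratic in $\bb$.

\subsection{Norms}

\begin{defi}
For $K\subset\R^{3+1}$, let $\osc_K(g,h)$ be the supremum of $|g(x)-g(y)|$ over
$x,y\in K$ with $|x-y|\leq h$. For $1\leq q\leq\infty$, we set
\[
\|g\|_{C^{1/2}_q(K)}=\sup_K|g|+\big\|\big(2^{l/2}\osc_K(g,2^{-l})\big)_{l\geq0}\big\|_{\ell^q}.
\]
\end{defi}
This is the Besov norm $B^{1/2}_{\infty,q}$. It decreases with $q$, and
$C^{1/2}_\infty$ is the H\"older space $C^{1/2}$. Locally, $C^\beta\subset C^{1/2}_1$
for $\beta>1/2$, and $C^{1/2}_2\subset H^{1/2}$ by the Gagliardo formula. The
space $H^{1/2}_{loc}$ always refers to the four spacetime variables.

\begin{defi}
For $g$ defined on $[0,T]\times\R^3$, with spatial Fourier transform $\hat g$
continuous in $t$, we set
\[
\|g\|_s=\int_{\R^3}\langle\xi\rangle^s\sup_{0\leq t\leq T}|\hat g(t,\xi)|\,d\xi,
\qquad \|g\|_\X=\|g\|_{1/2}+\|\partial_tg\|_{-1/2}.
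\]
For $\gamma\geq1$, we put $\|g\|_{s,\gamma}=\|e^{-\gamma t}g\|_s$ and
$\|g\|_{\X,\gamma}=\|g\|_{1/2,\gamma}+\|\partial_tg\|_{-1/2,\gamma}$.
\end{defi}
For functions with a fixed compact support, $\|g\|_{1/2}$ is controlled by the
$C^4$ norm. Throughout the paper, for $\omega_j\in S^2$ and $0<\lambda\leq1$,
\[
k_j=(1,\omega_j),\qquad u_j=-t+\omega_j\cdot x,\qquad \lambda_j=2^{-j}\lambda .
\]
The next lemma is proved in Appendix \ref{s:app}.

\begin{lem}\label{l:norms}
Let $s=\pm1/2$.
\begin{enumerate}[label=(\alph*)]
\item $\|gh\|_s\leq C\|g\|_{1/2}\|h\|_s$.
\item If $\eta$ is a spacetime covector with spatial part $\eta'$, then
$\|e^{i\eta\cdot x}g\|_s\leq C\langle\eta'\rangle^s\|g\|_{1/2}$.
\item If $\Box h=g$ and $(h,\partial_th)|_{t=0}=(0,h_1)$, then
$\|h\|_{\X,\gamma}\leq C_T(\|h_1\|_{-1/2}+\gamma^{-1}\|g\|_{-1/2,\gamma})$. If
$k_j\cdot\partial h=g$ and $h|_{t=0}=0$, then
$\|h\|_{1/2,\gamma}\leq\gamma^{-1}\|g\|_{1/2,\gamma}$.
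\item $\|g\|_{C^{1/2}_1([0,T]\times\R^3)}\leq C\|g\|_\X$.
\item If $W_1,\dots,W_N$ are smooth on a compact convex set $K$, then, with an
absolute constant $C$,
\[
\limsup_{\lambda\to0}\Big\|\sum_{j=1}^N\lambda_j^{1/2}W_je^{iu_j/\lambda_j}\Big\|_{C^{1/2}_q(K)}
\leq C\big\|(\sup\nolimits_K|W_j|)_j\big\|_{\ell^q}.
\]
\end{enumerate}
\end{lem}

\subsection{Notion of solution to YMHn}

\begin{defi}\label{d:sol}
Let $\U$ be a smooth pair with $\W(\U)=0$.
\begin{enumerate}
\item It is a \textbf{weak solution} to \eqref{YMHn} on an open set $\Omega$ if
there is a $\g$-valued Radon measure $f$ on $\Omega\times S^2$ such that
$\J^\nu(\U)=\int_{S^2}k^\nu f(\cdot,d\omega)$ and
$\int\langle k\cdot DY,df\rangle=0$ for all $Y\in C_c^\infty(\Omega\times S^2;\g)$.
\item It is a \textbf{regular solution} on $\R^{3+1}$ if there are a finite
positive Borel measure $\sigma$ on a compact metric space $\Sigma$, and continuous
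maps $s\mapsto\omega_s\in S^2$ and $s\mapsto f_s\in C^\infty(\R^{3+1};\g)$, such
that
\[
\J^\nu(\U)=\int_\Sigma k_s^\nu f_s\,d\sigma(s),\qquad k_s\cdot Df_s=0,\qquad
k_s=(1,\omega_s).
\]
\end{enumerate}
\end{defi}
Regular solutions include those with a smooth density on $\R^{3+1}\times S^2$.
They also include the solutions with finitely many directions,
\begin{equation}\label{finite}
\J^\nu(\U)=\sum_{j=1}^Nk_j^\nu\rho_j,\qquad \W(\U)=0,\qquad k_j\cdot D\rho_j=0.
\end{equation}

\section{Main results}\label{s:main}

\subsection{Main Theorems}

By a \emph{global solution} we mean a smooth solution to \eqref{YMH} on $\R^{3+1}$
with finite energy.

\begin{thm}\label{t:h}
Let $\U$ be any smooth pair on $\R^{3+1}$.
\begin{enumerate}
\item Under (H1) and (H2), there are global solutions $\U_n$ such that
$\U_n\to\U$ in $C^{1/2}_q(K)$ for every compact set $K$ and every $2<q\leq\infty$.
\item If smooth solutions to \eqref{YMH} converge to $\U$ locally uniformly and
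in $H^{1/2}_{loc}$, then $\U$ solves \eqref{YMH}. This applies to local
convergence in $C^{1/2}_q$ with $q\leq2$, and in $C^\beta$ with $\beta>1/2$.
\item If (H1) or (H2) fails, some smooth pairs are not limits of smooth
solutions, even in the sense of distributions.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:burnett}
\leavevmode
\begin{enumerate}
\item Let $\U_n$ be smooth solutions to \eqref{YMH} on an open set $\Omega$,
bounded in $H^{1/2}_{loc}$. Assume that they converge to a smooth pair $\U$ in
$C^\beta_{loc}$ for some $\beta>0$. Then $\U$ is a weak solution to \eqref{YMHn}.
\item Assume (H1), and let $\U$ be a regular solution to \eqref{YMHn}. Then there
are global solutions $\U_n$ which, on every compact set, are bounded in
$C^{1/2}_2$ (hence in $H^{1/2}_{loc}$) and converge to $\U$ in $C^{1/2}_q$ for
every $q>2$.
\end{enumerate}
\end{thm}

No gauge condition is assumed, and no smallness is required in either Theorem.
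We also obtain a counterpart of Birkhoff's universal entire function
\cite{Birkhoff}.

\begin{cor}\label{c:univ}
Under (H1) and (H2), there is one smooth solution to \eqref{YMH} on $\R^{3+1}$
such that every continuous pair is a locally uniform limit of its space
translates.
\end{cor}

\subsection{Steps of the proof}

The construction has five steps.
\begin{enumerate}[label=(\roman*)]
\item Any pair is close to a pair with $\W=0$. We add a high-frequency potential
which is deliberately not polarized, and which creates a source in the scalar
equation (Proposition \ref{p:scalar}).
\item A pair with $\W=0$ is close to an entire pair with $\W=0$ (Proposition
\ref{p:entire}).
\item An entire pair with $\W=0$ is \emph{exactly} a regular solution to
\eqref{YMHn} (Proposition \ref{p:rep}). Exactness matters. The density $f$ may be
huge, and in the non-abelian case it reacts to any change of $A$, so an
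approximate representation would be of no use.
\item A regular solution is close to a solution of \eqref{finite}.
\item Each density $\rho_j$ is replaced by high-frequency waves.
\end{enumerate}
Steps (iv) and (v) rest on one stability result, Proposition \ref{p:stab}. The
norm $\X$ is chosen for three reasons. Waves of amplitude $\lambda^{1/2}$ are
bounded in it. The term $\U\partial\U$ is controlled in it by Lemma
\ref{l:norms}(a), with no need for a null structure. Finally, an $O(1)$ source
which oscillates at frequency $1/\lambda$ has a small $\|\cdot\|_{-1/2}$ norm,
whether it is resonant or not.

The condition $q>2$ comes from the fact that the current is quadratic in the
amplitudes. A given current can be shared among $L$ dyadic frequencies, with
amplitudes $L^{-1/2}$, and this costs $L^{1/q-1/2}$ in $C^{1/2}_q$.

\section{First-order approximation}\label{s:approx}

Let $\U$ and $P_j,Q_j:Z_R\to\V$, $1\leq j\leq N$, be smooth on $Z_R$, with
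\begin{equation}\label{bg}
\J^\nu(\U)=\sum_jk_j^\nu\,P_j\wedge Q_j,\qquad\W(\U)=0,\qquad
k_j\cdot DP_j=k_j\cdot DQ_j=0.
\end{equation}
The directions $\omega_j$ need not be distinct. We write $P_j-iQ_j=(y_j,\psi_j)$,
with $y_j\in\g_\C$ and $\psi_j\in V_\C$. We choose a spatial unit vector $e_j$
orthogonal to $\omega_j$, which we identify with a one-form, and we define
\[
\bb_\lambda=\sum_j\lambda_j^{1/2}\,\Re\Big[\big(y_je_j+\lambda_jc_j\,dt,\ \psi_j\big)
e^{iu_j/\lambda_j}\Big],\qquad c_j=i\,(e_j\cdot Dy_j+\Phi\wedge\psi_j).
\]

\begin{prop}\label{p:wkb}
For $\chi\in C_c^\infty(B_R)$, we have, as $\lambda\to0$,
\[
\|\chi\bb_\lambda\|_\X=O(1),\qquad\|\chi\,\E(\U+\bb_\lambda)\|_{-1/2}=O(\lambda^{1/2}).
\]
For every compact convex set $K\subset Z_R$ and every $q$,
\begin{equation}\label{size}
\limsup_{\lambda\to0}\|\bb_\lambda\|_{C^{1/2}_q(K)}\leq
C\big\|\big(\sup\nolimits_K(|P_j|+|Q_j|)\big)_j\big\|_{\ell^q}.
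\end{equation}
\end{prop}

\begin{proof}
The bounds on $\bb_\lambda$ follow from Lemma \ref{l:norms}(b) and (e). Let us
call \emph{negligible} a finite sum of terms of one of the forms
\[
\lambda^{1/2}g_\lambda e^{i\eta\cdot x},\qquad\text{or}\qquad
g_\lambda e^{i\eta\cdot x}\ \text{ with }|\eta'|\geq1/\lambda,
\]
where $g_\lambda$ is bounded in $C^\infty$ on compact sets. By Lemma
\ref{l:norms}(b), the product of $\chi$ with a negligible term is
$O(\lambda^{1/2})$ for $\|\cdot\|_{-1/2}$. We go through the terms of
\eqref{expand}. The remainder $\mathcal R$ is negligible.

Consider the contribution of the $j$-th wave to $\Lin\bb_\lambda$, and omit the
index. There is no term of order $\lambda^{-3/2}$, because $k\cdot k=k\cdot e=0$.
Up to negligible terms, we find the real part of
\[
i\lambda_j^{-1/2}e^{iu/\lambda_j}\Big(2e_\nu\,k\cdot Dy
-k_\nu(e\cdot Dy+ic+\Phi\wedge\psi),\ \ 2k\cdot D\psi\Big).
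\]
This vanishes by \eqref{bg} and by the choice of $c$.

In $\Q(\bb_\lambda)$, the terms containing some $c_j$, or in which the derivative
falls on an amplitude, are negligible. The interaction of two different waves $i$
and $j$ is $O(1)$, and its spatial frequency is at least
$|2^i-2^j|/\lambda\geq1/\lambda$. It is therefore negligible too. It remains to
compute the self-interactions. Set $\theta=u_j/\lambda_j$ and
$w=P_j\cos\theta+Q_j\sin\theta$. Since $k_j\cdot e_j=0$, the $j$-th
self-interaction is
\[
\big(-(k_j)_\nu\,w\wedge\partial_\theta w,\ 0\big)=\big(-(k_j)_\nu\,P_j\wedge Q_j,\ 0\big).
\]
By \eqref{bg}, the sum of these terms cancels $\E(\U)$.
\end{proof}

\section{Initial data for exact solutions}\label{s:data}

The Cauchy data of a pair are $(A_i,E_i,\Phi,\Pi)$, where $E_i=F_{0i}$ and
$\Pi=D_0\Phi$. The component $\J_0=-D^iE_i-\Phi\wedge\Pi$ depends only on them,
and $\J_0=0$ is Gauss's law. We solve it twice by integrating an ordinary
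differential equation.

\begin{lem}\label{l:gauss}
Let $\chi\in C_c^\infty(\R^3)$ and $M>0$. Let $A_1$ and $r$ be smooth and
$\g$-valued near the support of $\chi$, with $\|\chi A_1\|_{1/2}\leq M$. There is
$Y\in C_c^\infty(\R^3;\g)$ such that $\partial_1Y+[A_1,Y]=r$ in the interior of
$\{\chi=1\}$ and
\[
\|Y\|_{-1/2}\leq C(\chi,M)\|\chi r\|_{-1/2}.
\]
\end{lem}

\begin{proof}
Let $Y_0$ solve $\partial_1Y_0+[\chi A_1,Y_0]=\chi r$, with $Y_0=0$ for $x^1$ very
negative. It vanishes for $|(x^2,x^3)|$ large, and it does not depend on $x^1$
for $x^1$ large. Hence, for $\kappa>0$, $Y_\kappa=e^{-\kappa x^1}Y_0$ is a Schwartz
function, and
\[
(\partial_1+\kappa)Y_\kappa=e^{-\kappa x^1}\chi r-[\chi A_1,Y_\kappa].
\]
As $|i\xi_1+\kappa|\geq\kappa$, Lemma \ref{l:norms}(a) gives
\[
\kappa\|Y_\kappa\|_{-1/2}\leq C(\chi,\kappa)\|\chi r\|_{-1/2}+CM\|Y_\kappa\|_{-1/2}.
\]
We take $\kappa=2CM$ and $Y=\chi Y_0=(\chi e^{\kappa x^1})Y_\kappa$, and we apply
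Lemma \ref{l:norms}(a) again.
\end{proof}

\begin{lem}\label{l:ext}
Smooth data which satisfy Gauss's law on $B_{R+2}$ coincide on $B_R$ with data
which satisfy Gauss's law on $\R^3$ and belong to all the spaces $H^m(\R^3)$.
\end{lem}

\begin{proof}
Multiply the data by a cutoff equal to $1$ on $B_R$ and supported in $B_{R+1}$.
The defect $h=D^iE_i+\Phi\wedge\Pi$ is then supported in
$\{R\leq|x|\leq R+1\}$. Let $\varepsilon$ solve
$\partial_r\varepsilon+[A_r,\varepsilon]=-|x|^2h$ along the rays from the origin,
with $\varepsilon=0$ on $B_R$. Adding $\varepsilon\,x_i/|x|^3$ to $E_i$ removes the
defect. For $|x|$ large, $\varepsilon$ depends only on $x/|x|$, so the added field
is in every $H^m$.
\end{proof}

\section{Exact multiphase high-frequency solutions}\label{s:exact}

\subsection{Stability}

\begin{prop}\label{p:stab}
Let $R,T,M>0$, and let $\chi\in C_c^\infty(B_{R+T+1})$ be equal to $1$ on
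$B_{R+T}$. There are $\delta_0,C>0$ with the following property, for every
$N\geq0$ and all directions $\omega_j$. Let $\U$ and $\rho_1,\dots,\rho_N$ be
smooth on $Z_{R+T+1}$, with $k_j\cdot D\rho_j=0$. Set
$\mathbf r=\E(\U)-(\sum_j(k_j)_\nu\rho_j,0)$, and assume that
\[
\|\chi\U\|_\X+\sum_j\|\chi\rho_j\|_{1/2}\leq M,\qquad
\delta:=\|\chi\mathbf r\|_{-1/2}\leq\delta_0.
\]
Then there are $\bb$ and $\varrho_j$, smooth on $[0,T]\times\R^3$ and vanishing at
$t=0$, such that $\|\bb\|_\X\leq C\delta$ and $(\U+\bb,\rho_j+\varrho_j)$ solves
\eqref{finite} on $Z_R$.
\end{prop}

For $N=0$, the system \eqref{finite} is \eqref{YMH}.

\begin{proof}
\emph{The reduced system.} Let $r_0$ be the time component of the first entry of
$\mathbf r$. We apply Lemma \ref{l:gauss} to $A_1$ and $r_0$ at $t=0$, which gives
$Y$ with $\|Y\|_{-1/2}\leq C\delta$. We solve on $[0,T]\times\R^3$
\begin{equation}\label{reduced}
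\begin{cases}
\Box\bb=\mathcal N(\chi\U+\bb)-\mathcal N(\chi\U)
+\big(\sum_j(k_j)_\nu\varrho_j,0\big)-\chi\mathbf r,\\
k_j\cdot\partial\varrho_j=-[k_j\cdot(\chi A+a),\varrho_j]-[k_j\cdot a,\chi\rho_j],
\end{cases}
\end{equation}
with $\bb=0$, $\varrho_j=0$ and $\partial_t\bb=(Y\,dx^1,0)$ at $t=0$.

Let $\mathcal T$ be the map which evaluates the right-hand sides at a given
$(\bb,\varrho)$ and solves the resulting linear equations with these data. We use
the norm $\|\bb\|_{\X,\gamma}+\sum_j\|\varrho_j\|_{1/2,\gamma}$. On the ball of
radius $e^{-\gamma T}$, the norm without weight is at most $1$. By Lemma
\ref{l:norms}(a), in which the weight may be put on either factor,
\[
\|\mathcal N(\U_1)-\mathcal N(\U_2)\|_{-1/2,\gamma}\leq
C(1+\|\U_1\|_\X+\|\U_2\|_\X)^2\,\|\U_1-\U_2\|_{\X,\gamma}.
\]
The same lemma shows that the right-hand sides of the transport equations are
Lipschitz on this ball for $\sum_j\|\cdot\|_{1/2,\gamma}$, with constant $C(1+M)$.
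By Lemma \ref{l:norms}(c), $\mathcal T$ has Lipschitz constant at most
$C_T(1+M)^2/\gamma$, independently of $N$. We fix $\gamma$ so that this is at most
$1/2$. The norm of $\mathcal T(0)$ is at most $C\delta$. For $\delta_0$ small,
$\mathcal T$ thus has a fixed point in the interior of the ball, with
$\|\bb\|_\X\leq C\delta$.

The map $\mathcal T$ is polynomial in the unknowns and in the given functions
$\chi\U$, $\chi\rho_j$, $\chi\mathbf r$, $Y$. These are smooth and compactly
supported, so their space translates depend smoothly on the translation parameter
in our norms. By the implicit function theorem, the same is true of the fixed
point. Hence all its space derivatives have finite norm, and \eqref{reduced} then
shows that it is smooth.

\emph{Propagation of the gauge.} Set $\U'=\U+\bb$, $\rho_j'=\rho_j+\varrho_j$ and
$\Gamma=\partial^\mu a_\mu$. On $Z_{R+T}$, where $\chi=1$, \eqref{schem} and
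\eqref{reduced} give
\begin{equation}\label{defect}
\J_\nu(\U')-\sum_j(k_j)_\nu\rho_j'=-\partial_\nu\Gamma,\qquad\W(\U')=0,\qquad
k_j\cdot D'\rho_j'=0.
\end{equation}
We apply $D'^\nu$ to the first equation and use \eqref{noether}. This yields the
linear wave equation
\[
\Box\Gamma+[A'^\nu,\partial_\nu\Gamma]=0.
\]
At $t=0$ we have $\Gamma=0$. The Cauchy data of $\U'$ and $\U$ differ only by the
term $Y$ in $E_1$. So the time component of \eqref{defect} reads
$-\partial_t\Gamma=r_0-D_1Y=0$ on $\{0\}\times B_{R+T}$. By finite speed of
propagation, $\Gamma=0$ on $Z_R$, and \eqref{defect} becomes \eqref{finite}.
\end{proof}

\subsection{Global solutions}

We use the theorem of Eardley and Moncrief \cite{EM}: data which lie in all the
spaces $H^m(\R^3)$ and satisfy Gauss's law give rise to a global solution to
\eqref{YMH} in the temporal gauge $A_0=0$. In this gauge, the equations form a
semilinear symmetric hyperbolic system for $(A,F,\Phi,D\Phi)$. Smooth solutions
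are therefore unique in domains of dependence.

\begin{prop}\label{p:global}
Let $\U$ be a smooth solution to \eqref{YMH} on $Z_{R+T+2}$, and let
$K\subset(0,T)\times B_R$ be compact. Then $\U$ coincides on $K$ with a global
solution.
\end{prop}

\begin{proof}
Let $g$ solve $\partial_tg=gA_0$ with $g|_{t=0}=1$, so that $g\cdot\U$ is in
temporal gauge. By Lemma \ref{l:ext} and \cite{EM}, there is a global solution
$\widetilde\U$ equal to $g\cdot\U$ on $Z_R$. Take
$\theta\in C_c^\infty((0,T)\times B_R;[0,1])$ equal to $1$ near $K$. The function
$\tilde g(t,x)=g(\theta(t,x)t,x)$ extends by $1$ to $\R^{3+1}$, and
$\tilde g^{-1}\cdot\widetilde\U$ is the required solution.
\end{proof}

\section{Construction of the background}\label{s:back}

A function on $\R^{3+1}$ is called \emph{entire} if it extends holomorphically to
$\C^4$.

\subsection{The Klein-Gordon equation}

\begin{prop}\label{p:scalar}
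Assume (H2). Let $\U$ be a smooth pair on $\R^{3+1}$, and let $q>2$ and
$R,T,\epsilon>0$. There is a smooth pair $\U'$ on $Z_R$ with $\W(\U')=0$ and
$\|\U'-\U\|_{C^{1/2}_q(Z_R)}\leq\epsilon$.
\end{prop}

\begin{proof}
We may assume that $d=\dim V\geq1$. Fix one direction $k=(1,\omega)$, and let
$u=-t+\omega\cdot x$. Transporting an orthonormal basis of $V$ from $t=0$, we get
smooth fields $\psi_1,\dots,\psi_d$ with $k\cdot D\psi_l=0$, which form a basis at
each point. By (H2), the linear map $(X_l)\in\g^d\mapsto\sum_lX_l\psi_l\in V$ is
onto at each point. Its right inverse of minimal norm provides smooth
$\g$-valued functions $X_l$ with
\[
\sum_lX_l\psi_l=2\W(\U).
\]
Let $\psi_l'$ solve $2k\cdot D\psi_l'=-X_l\Phi$, with $\psi'_l=0$ at $t=0$.

Given an integer $L$, let $j\mapsto l(j)$ take each value $1,\dots,d$ exactly $L$
times for $1\leq j\leq Ld$. With $\theta_j=u/\lambda_j$, we define
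$\bb=(a,\phi)$ by
\[
a=L^{-1/2}\sum_j\lambda_j^{1/2}X_{l(j)}\sin\theta_j\,dt,\qquad
\phi=L^{-1/2}\sum_j\lambda_j^{1/2}\big(\psi_{l(j)}\cos\theta_j+\psi'_{l(j)}\sin\theta_j\big).
\]
We compute $\W(\U+\bb)$ from \eqref{expand}, for $L$ fixed, up to terms which are
negligible in the sense of the proof of Proposition \ref{p:wkb}. The linear
contribution of the $j$-th wave is
\[
(L\lambda_j)^{-1/2}\big(-2k\cdot D\psi_l\,\sin\theta_j
+(2k\cdot D\psi_l'+X_l\Phi)\cos\theta_j\big)=0.
\]
The quadratic term is $2a^\mu\partial_\mu\phi+(\partial^\mu a_\mu)\phi$. The
interactions of different waves are negligible, and the $j$-th self-interaction is
\[
L^{-1}X_l\big(2\sin\theta_j(-\psi_l\sin\theta_j+\psi_l'\cos\theta_j)
+\cos\theta_j(\psi_l\cos\theta_j+\psi_l'\sin\theta_j)\big).
\]
This equals $-X_l\psi_l/(2L)$ plus second harmonics, which are negligible. The sum
over $j$ of these mean values is $-\W(\U)$. Therefore, for a cutoff $\chi$ equal to
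$1$ on $B_R$,
\[
\|\chi\W(\U+\bb)\|_{-1/2}=O(\lambda^{1/2}).
\]

Let $\widetilde D$ be the covariant derivative of $\chi(A+a)$, a potential which is
bounded in $\X$ as $\lambda\to0$. Let $\varphi$ be the smooth solution to
$\widetilde D^\mu\widetilde D_\mu\varphi=-\chi\W(\U+\bb)$ with zero data. Lemma
\ref{l:norms}(a) and (c), with $\gamma$ large and independent of $\lambda$, give
$\|\varphi\|_\X=O(\lambda^{1/2})$. The pair $\U'=\U+\bb+(0,\varphi)$ satisfies
$\W(\U')=0$ on $Z_R$. By Lemma \ref{l:norms}(d) and (e),
\[
\limsup_{\lambda\to0}\|\U'-\U\|_{C^{1/2}_q(Z_R)}\leq CL^{1/q-1/2},
\]
with $C$ independent of $L$. We choose $L$ large, and then $\lambda$ small.
\end{proof}

\begin{prop}\label{p:entire}
A smooth pair on $Z_{R+T+1}$ with $\W=0$ is the limit in $C^1(Z_R)$ of entire
pairs with $\W=0$.
\end{prop}

\begin{proof}
Approximate $A$ on $\overline{Z_{R+T}}$, and $(\Phi,\partial_t\Phi)|_{t=0}$ on
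$\overline{B_{R+T}}$, by polynomials in the $C^6$ norm. Solve the linear equation
$D^\mu D_\mu\Phi=0$ with these coefficients and data. The solutions are entire by
Lemma \ref{l:ck}. They converge to $\Phi$ in $C^1(Z_R)$ by energy estimates on
truncated cones and the Sobolev embedding.
\end{proof}

\subsection{Representation of currents by null transport}\label{s:rep}

\begin{prop}\label{p:rep}
Every entire pair $\U$ with $\W(\U)=0$ is a regular solution to \eqref{YMHn}.
\end{prop}

\begin{proof}
The current $J^\nu=\J^\nu(\U)$ is entire, and $D_\nu J^\nu=0$ by \eqref{noether}.

\emph{Reduction to planar currents.} Let $H$ solve $D_1H=-D_0J^0-D_2J^2$, with
$H=0$ on $\{x^1=0\}$. This is a linear ordinary differential equation with entire
coefficients, so $H$ is entire, and it is $\g$-valued at real points. Then
\[
J=(J^0,H,J^2,0)+(0,J^1-H,0,J^3),
\]
and both terms are covariantly conserved. We represent the first one with
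directions on the great circle $\{\omega^3=0\}$. Exchanging $x^2$ and $x^3$ gives
the representation of the second one, and $\Sigma$ is then the disjoint union of
two circles. So we may assume that $J^3=0$.

\emph{Planar currents.} Let $\zeta=e^{i\vartheta}$ and
$k=(1,\cos\vartheta,\sin\vartheta,0)$. With $D_\pm=\frac12(D_1\mp iD_2)$, we have
\[
k\cdot D=D_0+\zeta D_++\zeta^{-1}D_-.
\]
Set $I=J^1-iJ^2$. For $\zeta\in\C$, we consider on $\C^4$ the equation
\begin{equation}\label{spectral}
(D_-+\zeta D_0+\zeta^2D_+)h=-D_+J^0-D_0I-\zeta D_+I.
\end{equation}
In the holomorphic coordinates $z=x^1+ix^2$ and $\tilde z=x^1-ix^2$, its principal
part is the constant vector field
$\partial_{\tilde z}+\zeta\partial_t+\zeta^2\partial_z$. In the coordinates
\[
(\tilde z,\ t-\zeta\tilde z,\ z-\zeta^2\tilde z,\ x^3),
\]
equation \eqref{spectral} is a linear ordinary differential equation in
$\tilde z$, with coefficients entire in all the variables and in $\zeta$. Its
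solution $h$ with $h=0$ on $\{\tilde z=0\}$ is therefore entire in $(x,\zeta)$.

At real points, and for $|\zeta|=1$, we define the $\g$-valued function
\[
f_\vartheta=J^0+2\Re\big(\zeta I+\zeta^2h(\cdot,\zeta)\big).
\]
The term $\Re(\zeta^2h)$ contains only Fourier modes $e^{im\vartheta}$ with
$|m|\geq2$. Hence $\frac1{2\pi}\int_0^{2\pi}k^\nu f_\vartheta\,d\vartheta=J^\nu$.
The operator $k\cdot D$ is real, so
\begin{align*}
k\cdot Df_\vartheta&=D_0J^0+2\Re(D_-I)
+2\Re\Big(\zeta\big[D_+J^0+D_0I+\zeta D_+I+(D_-+\zeta D_0+\zeta^2D_+)h\big]\Big).
\end{align*}
The bracket vanishes by \eqref{spectral}. What remains is
$D_0J^0+D_1J^1+D_2J^2=0$.
\end{proof}

\section{Limits of bounded sequences}\label{s:forward}

In this section we prove point 1 of Theorem \ref{t:burnett}. We may assume that
$\beta<1$. Let $\bb_n=\U_n-\U$, so that \eqref{expand} becomes
\begin{equation}\label{eqbn}
0=\E(\U)+\Lin\bb_n+\Q(\bb_n)+\mathcal R(\U,\bb_n).
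\end{equation}
We use the nondegenerate Hermitian form
\[
\langle\bb,\bb'\rangle=\langle a^\nu,\overline{a'_\nu}\rangle+\langle\phi,\overline{\phi'}\rangle,
\qquad(\bb,\bb')=\int\langle\bb,\bb'\rangle\,dx.
\]
The operator $\Lin$ is symmetric for this form, because it is, up to sign, the
Hessian at $\U$ of the action
$\int\frac14\langle F^{\mu\nu},F_{\mu\nu}\rangle+\frac12\langle D^\mu\Phi,D_\mu\Phi\rangle$.
All the pseudodifferential operators below are classical, with kernel compactly
supported in $\Omega\times\Omega$.

\begin{lem}\label{l:tri}
If $\mathsf P$ has order at most $0$, then $(\Lin\bb_n,\mathsf P\bb_n)\to0$.
\end{lem}

\begin{proof}
The operator $\mathsf P$ is bounded on $C^\beta$ and on $H^{1/2}$. So
$\mathbf c_n=\mathsf P\bb_n$ tends uniformly to $0$ and is bounded in $H^{1/2}$. In
\eqref{eqbn}, only the term $\Q(\bb_n)$ needs attention. With norms taken after
multiplication by a fixed cutoff,
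\[
|(\Q(\bb_n),\mathbf c_n)|\leq C\|\bb_n\|_{H^{1/2}}
\big(\|\bb_n\|_{L^\infty}\|\mathbf c_n\|_{H^{1/2}}
+\|\bb_n\|_{H^{1/2}}\|\mathbf c_n\|_{L^\infty}\big)\to0.
\]
Here we used the duality between $H^{1/2}$ and $H^{-1/2}$, and the product
estimate in $H^{1/2}\cap L^\infty$.
\end{proof}

\subsection{The defect measure and its polarization}

The sequence $\bb_n$ tends weakly to $0$ in $H^{1/2}_{loc}$. By G\'erard
\cite{Gerard} and Tartar \cite{Tartar}, a subsequence has a microlocal defect
measure, which is a nonnegative Hermitian matrix of Radon measures on
$\Omega\times S^3$. We diagonalize its density with respect to its trace
$\mathfrak m$. This gives finitely many bounded Borel fields
$\mathbf w=(y_\nu,\psi)$ such that, for every operator $\mathsf P$ of order $1$ with
principal symbol $p$,
\begin{equation}\label{mdm}
(\mathsf P\bb_n,\bb_n)\to\int\langle p(x,\xi)\mathbf w,\mathbf w\rangle\,d\mathfrak m.
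\end{equation}
The sum over these fields is implicit here and below.

We apply Lemma \ref{l:tri} to all matrix operators of order $-1$. By \eqref{mdm},
the principal symbol of $\Lin$ annihilates the defect measure, and hence each
$\mathbf w$. This means that, $\mathfrak m$-almost everywhere,
\[
(\xi\cdot\xi)\,y_\nu=\xi_\nu\,(\xi\cdot y),\qquad(\xi\cdot\xi)\,\psi=0,
\]
the products being those of the Minkowski metric. Let $\mathcal C$ be the set
$\{\xi\cdot\xi=0\}$. There are two cases:
\begin{equation}\label{pol}
\text{on }\mathcal C:\ \ \xi\cdot y=0;\qquad\qquad
\text{off }\mathcal C:\ \ \psi=0\ \text{ and }\ y_\nu=\xi_\nu c\ \text{ for some }c\in\g_\C.
\end{equation}
The second case describes pure gauge oscillations. We shall see that they drop
out, which is why no gauge condition is needed.

\subsection{The backreaction}

Set $\varrho=i([\bar y^\mu,y_\mu]+\bar\psi\wedge\psi)$, which takes its values in
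$\g$. In \eqref{eqbn}, the terms $\Lin\bb_n$ and $\mathcal R$ tend to $0$ as
distributions, and so do the total derivatives in $\Q(\bb_n)$. By \eqref{mdm},
\[
\E(\U)=-\lim\Q(\bb_n)=\int_{S^3}\big(\xi_\nu\varrho-i[\xi\cdot\bar y,y_\nu],\ \
-i(\xi\cdot\bar y)\psi\big)\,\mathfrak m(\cdot,d\xi).
\]
The second entry vanishes in both cases of \eqref{pol}, so $\W(\U)=0$. Off
$\mathcal C$, the two terms of the first entry are both equal to
$i(\xi\cdot\xi)\xi_\nu[\bar c,c]$, and they cancel. On $\mathcal C$, the first entry
is $\xi_\nu\varrho$, and we can write $\xi^\nu=\xi^0k^\nu$ with $k=(1,\omega)$. Let
$f$ be the image of $\xi^0\varrho\,\mathfrak m|_{\mathcal C}$ under
$(x,\xi)\mapsto(x,\omega)$. We have obtained
$\J^\nu(\U)=\int k^\nu f(\cdot,d\omega)$.

\subsection{The transport equation}

Let $X(x,\xi)$ be a smooth $\g$-valued symbol, homogeneous of degree $0$ in $\xi$
and compactly supported in $x$. Quantizing its components in a basis of $\g$, we
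get an operator $\mathsf P$ which acts on each $a_\nu$ and on $\phi$ through the
representation. By the symmetry of $\Lin$ and Lemma \ref{l:tri},
\begin{equation}\label{comm}
([\Lin,\mathsf P]\bb_n,\bb_n)=(\mathsf P\bb_n,\Lin\bb_n)-(\Lin\bb_n,\mathsf P^*\bb_n)\to0.
\end{equation}
The commutator $[D_\mu,\mathsf P]$ has order $0$ and principal symbol $D_\mu X$.
Thus $[\Lin,\mathsf P]$ has order $1$. By the equivariance of $\wedge$, its
principal symbol sends $\mathbf w$ to
\[
i\Big(2[\xi\cdot DX,y_\nu]-\xi_\nu[D^\mu X,y_\mu]-[D_\nu X,\xi\cdot y]
+\xi_\nu(X\Phi)\wedge\psi,\ \ 2(\xi\cdot DX)\psi-(\xi\cdot y)X\Phi\Big).
\]
We pair this with $\mathbf w$ and use \eqref{pol}. Each term containing $\Phi$
involves both $\psi$ and $\xi\cdot y$, up to conjugation, so it vanishes. Off
$\mathcal C$, the remaining terms are
$i(2-1-1)(\xi\cdot\xi)\langle[\xi\cdot DX,c],\bar c\rangle=0$. On $\mathcal C$, we
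find
\[
2i\big\langle\xi\cdot DX,\ [y_\nu,\bar y^\nu]+\psi\wedge\bar\psi\big\rangle
=-2\langle\xi\cdot DX,\varrho\rangle.
\]
By \eqref{mdm} and \eqref{comm},
$\int_{\mathcal C}\langle\xi\cdot DX,\varrho\rangle\,d\mathfrak m=0$. Given
$Y\in C_c^\infty(\Omega\times S^2;\g)$, we choose $X$ equal to $Y(x,\omega)$ on
$\mathcal C$. This gives $\int\langle k\cdot DY,df\rangle=0$, and point 1 of Theorem
\ref{t:burnett} is proved.\qed

\section{Putting everything together}\label{s:end}

\subsection{Proof of the Theorems}

Let $K_n=[-n,n]\times\overline{B_n}$ and $q_n=2+1/n$. When working on $K_n$, we
translate the time so that $K_n\subset(0,T)\times B_{n+1}$. Each step below reduces
the radius of the cylinder $Z_R$ by at most $T+2$, so we start with $R$ large
enough.

\begin{proof}[Proof of point 2 of Theorem \ref{t:burnett}]
Fix $n$, and let $\epsilon>0$. We cut $\Sigma$ into finitely many Borel sets of
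diameter at most $\epsilon$, and we pick a point in each of them. Repeating the
points if necessary, we get points $s_j$ and weights $0<m_j\leq\epsilon$ with
$\sum_jm_j=\sigma(\Sigma)$. Set $k_j=k_{s_j}$ and $\rho_j=m_jf_{s_j}$. By uniform
continuity,
\[
\sum_jk_j^\nu\rho_j\to\J^\nu(\U)\quad\text{in }C^\infty_{loc}\text{ as }\epsilon\to0.
\]
Moreover $k_j\cdot D\rho_j=0$, and
$\sum_j\|\chi\rho_j\|_{1/2}\leq\sigma(\Sigma)\sup_s\|\chi f_s\|_{1/2}$ is bounded
independently of $\epsilon$. Proposition \ref{p:stab} provides solutions
$(\U^\epsilon,\rho_j^\epsilon)$ to \eqref{finite} on a cylinder, with
$\|\U^\epsilon-\U\|_\X\to0$ and $\rho_j^\epsilon=\rho_j$ at $t=0$.

By (H1), $\g$ has a basis of the form $(P_l\wedge Q_l)_l$. We write
$f_{s_j}|_{t=0}=\sum_lf_j^l\,P_l\wedge Q_l$. Let $P_{jl}$ and $Q_{jl}$ be parallel
along $k_j$ for the connection $A^\epsilon$, with initial values
$m_j^{1/2}f_j^lP_l$ and $m_j^{1/2}Q_l$. By equivariance,
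$\sum_lP_{jl}\wedge Q_{jl}$ is parallel along $k_j$. It equals $\rho_j^\epsilon$ at
$t=0$, and hence on a smaller cylinder. Parallel transport preserves lengths, both
for $A$ and for $A^\epsilon$, so that pointwise
\[
|P_{jl}|+|Q_{jl}|\leq Cm_j^{1/2}(1+|f_{s_j}|).
\]
After relabeling the couples $(j,l)$, we are in the situation \eqref{bg}.

We fix $\epsilon$ and let $\lambda\to0$. By Proposition \ref{p:wkb}, the pairs
$\U^\epsilon+\bb_\lambda$ satisfy the hypotheses of Proposition \ref{p:stab}, with
$N=0$, a fixed $M$ and $\delta=O(\lambda^{1/2})$. They are therefore within
$O(\lambda^{1/2})$ in $\X$ of exact solutions to \eqref{YMH}. By Proposition
\ref{p:global}, these coincide on $K_n$ with global solutions
$\U^{\epsilon,\lambda}$. Lemma \ref{l:norms}(d) and \eqref{size} give, for
$p\leq n$ and $2\leq q<\infty$,
\[
\limsup_{\lambda\to0}\|\U^{\epsilon,\lambda}-\U^\epsilon\|_{C^{1/2}_q(K_p)}
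\leq C\,\epsilon^{\frac12-\frac1q}\,\sigma(\Sigma)^{\frac1q}
\Big(1+\sup_{s\in\Sigma}\sup_{K_p}|f_s|\Big),
\]
where $C$ depends only on $G$ and $V$. Choosing $\epsilon$ and then $\lambda$, we
get a global solution $\U_n$ with
\[
\|\U_n-\U\|_{C^{1/2}_{q_n}(K_n)}\leq\frac1n,\qquad
\|\U_n-\U\|_{C^{1/2}_2(K_p)}\leq1+C\sigma(\Sigma)^{\frac12}\Big(1+\sup_{s\in\Sigma}\sup_{K_p}|f_s|\Big)
\]
for all $p\leq n$. Since the norms decrease with $q$, this ends the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:h}]
For point 1, fix $n$. By Propositions \ref{p:scalar} and \ref{p:entire}, there is
an entire pair $\U'$ with $\W(\U')=0$ and
$\|\U'-\U\|_{C^{1/2}_{q_n}(K_n)}\leq1/n$. By Proposition \ref{p:rep}, it is a
regular solution to \eqref{YMHn}. By point 2 of Theorem \ref{t:burnett}, there is a
global solution $\U_n$ with $\|\U_n-\U'\|_{C^{1/2}_{q_n}(K_n)}\leq1/n$. This
sequence has the required property.

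For point 2, we use \eqref{eqbn}. The duality between $H^{1/2}$ and $H^{-1/2}$
shows that $\Q(\bb_n)\to0$ as distributions, and so do $\Lin\bb_n$ and $\mathcal R$.
Hence $\E(\U)=0$.

For point 3, let $\U$ be a solution. If $X\neq0$ acts trivially on $\V$, then
$\langle X,A\rangle$ solves the vacuum Maxwell equations. If $v\neq0$ is fixed by
$G$, then $\Box\langle v,\Phi\rangle=0$. These linear equations pass to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:univ}]
By Theorem \ref{t:h} and separability, there is a sequence of global solutions
$\U_n$, each tail of which is dense among the continuous pairs. Let $g_n$ put
$\U_n$ in temporal gauge, with $g_n|_{t=0}=1$. Multiply the Cauchy data of $\U_n$
by a cutoff $\chi_n$, with values in $[0,1]$, equal to $1$ on $B_{2n}$ and
supported in $B_{2n+1}$. Restore Gauss's law by adding to $E_1$ the solution of the
corresponding differential equation in $x^1$ which vanishes on $\{x^1=0\}$. The
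new data are unchanged on $B_{2n}$, and they are supported in the slab
$\{|x^2|\leq2n+1\}$.

We translate these data along the $x^2$-axis into disjoint slabs, and we add them.
By Lemma \ref{l:ext}, \cite{EM} and uniqueness in domains of dependence, the sum
generates a smooth solution on $\R^{3+1}$ in temporal gauge. Up to translation, it
coincides with $g_n\cdot\U_n$ in the interior of $K_n$. We undo $g_n$ there with the
translate of $g_n(\chi_n(x)t,x)^{-1}$, which equals $1$ outside the $n$-th slab.
The resulting solution has, for each $n$, a translate equal to $\U_n$ in the
interior of $K_n$.
\end{proof}

\subsection{Comparison with the literature}

The closest works are those of Jeanne \cite{Jeanne} and Salvi \cite{Salvi}. Jeanne
justifies geometric optics with one phase for the Yang-Mills-Higgs-Dirac system,
from approximate solutions of high order. Salvi treats finitely many coherent
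phases for KGM, from a first-order approximation. The scaling $\lambda^{1/2}$, the
polarization and the form of the backreaction in Section \ref{s:approx} come from
these works. They allow curved phases, whereas we only use plane ones. In exchange
we need no coherence assumption, and we reach a continuum of directions, on
arbitrarily long time intervals. Neither work describes the set of all limits.

Several of our tools have a history. Wiener algebras were introduced in multiphase
geometric optics by Joly, M\'etivier and Rauch \cite{JMR}, see also \cite{CDS}. The
point here is that the weight $\langle\xi\rangle^{1/2}$ absorbs the derivative in
the nonlinearity. Sharing a quadratic interaction among lacunary frequencies is the
device of Bourgain and Pavlovi\'c \cite{BP}. The passage from finitely many
directions to a density follows the program of Huneau and Luk for the Einstein
equations \cite{HL3}, and the use of defect measures in Section \ref{s:forward}
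follows \cite{HL1,HL2}. The complex parameter $\zeta$ of Proposition \ref{p:rep} is
inspired by Whittaker's formula \cite{Whittaker} and by Novikov's inversion of the
attenuated X-ray transform \cite{Novikov}.

\subsection{Regularity of the background}

The bound in $H^{1/2}_{loc}$ cannot be added to Theorem \ref{t:h}, because
\eqref{YMHn} is a real restriction on a smooth pair.

\begin{prop}
Let $X\in\g$ be a unit vector, let $a\in C^\infty(\R)$, and set
$\U=(a(t)X\,dx^1,0)$. If $\U$ is a weak solution to \eqref{YMHn} on $\R^{3+1}$, then
$a$ is real analytic.
\end{prop}

\begin{proof}
Since $DX=0$, the scalar measure $g=\langle f,X\rangle$ satisfies
$(\partial_t+\omega\cdot\nabla)g=0$, and $\int\omega^1g(\cdot,d\omega)=-a''(t)$. Let
$\varphi\in C_c^\infty(B_1)$ have integral $1$, and let $I$ be a bounded open
interval. For $\theta\in C_c^\infty(I)$, we use the transport equation $m$ times and
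get
\[
\Big|\int a''\,\theta^{(m)}\,dt\Big|
=\Big|\int\omega^1\,\theta\,(\omega\cdot\nabla)^m\varphi\,dg\Big|
\leq C_I\,\|\theta\|_{L^\infty}\sup_\omega\|(\omega\cdot\nabla)^m\varphi\|_{L^\infty}.
\]
We take for $\varphi$ the $(m+1)$-fold convolution of a standard mollifier of radius
$1/(m+1)$. The last supremum is then at most $C^{m+1}m!$. So
$\|a^{(m+2)}\|_{L^1(I)}\leq C_IC^{m+1}m!$ for all $m$, and $a$ is analytic.
\end{proof}

Under (H1), the same pair is a limit of a bounded sequence as soon as $a$ is
entire, by Proposition \ref{p:rep} and Theorem \ref{t:burnett}.

We have left three questions open. We do not know whether every weak solution to
\eqref{YMHn}, with a measure $f$, is the limit of a bounded sequence. Our converse
concerns regular solutions, as does the reverse conjecture stated in \cite{HL3}. We
do not treat a nonlinear Higgs potential, because Proposition \ref{p:entire} uses
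the linearity of the equation for $\Phi$. Finally, we give no estimate of the
energy needed to reach a given accuracy in Theorem \ref{t:h}.

\section{Appendix}\label{s:app}

\subsection{Proof of Lemma \ref{l:norms}}

Points (a) and (b) follow from Peetre's inequality
$\langle\xi+\eta\rangle^s\leq C\langle\xi\rangle^{1/2}\langle\eta\rangle^s$, valid
for $s=\pm1/2$.

For (c), we write Duhamel's formula for each $\xi$. We use
$|\sin(t|\xi|)|/|\xi|\leq C_T\langle\xi\rangle^{-1}$ and
$\int_0^te^{-\gamma(t-t')}dt'\leq\gamma^{-1}$. The propagator of the transport
equation has modulus $1$.

For (d), set
$m(\xi)=\sup_t|\hat g|+\langle\xi\rangle^{-1}\sup_t|\partial_t\hat g|$. Then
$\sup|g|\leq C\int m\,d\xi$ and
\[
\osc(g,h)\leq C\int\min(1,h\langle\xi\rangle)\,m(\xi)\,d\xi.
\]
We conclude with
$\sum_{l\geq0}2^{l/2}\min(1,2^{-l}\langle\xi\rangle)\leq C\langle\xi\rangle^{1/2}$.

For (e), the supremum of the sum is $O(\lambda^{1/2})$. The $j$-th term $g_j$
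satisfies
\[
2^{l/2}\osc_K(g_j,2^{-l})\leq C\sup_K|W_j|\,
\min\big(2^{l-j}\lambda,\ (2^{l-j}\lambda)^{-1}\big)^{1/2}
+C2^{-l/2}\lambda^{1/2}\|W_j\|_{C^1(K)}.
\]
The sequence $\min(2^i\lambda,(2^i\lambda)^{-1})^{1/2}$ is summable over
$i\in\mathbb Z$, uniformly in $\lambda$. Young's inequality gives the result.\qed

\subsection{Entire solutions of linear wave equations}

The following global form of the Cauchy-Kovalevskaya theorem is classical.

\begin{lem}\label{l:ck}
If $A$ and the Cauchy data of $\Phi$ at $t=0$ are entire, then the solution to
$D^\mu D_\mu\Phi=0$ is entire.
\end{lem}

\begin{proof}
The vector $\Psi=(\Phi,\partial\Phi)$ solves a system
$\partial_t\Psi=(M^i\partial_i+B)\Psi$, with $M^i$ constant and $B$ entire. Let
$\Psi_0$ be its initial value, and set
\[
\Psi_{n+1}(t)=\int_0^t(M^i\partial_i+B)\Psi_n\,dt',\qquad t\in\C.
\]
Let $\Delta_R\subset\C^3$ be the polydisc of radius $R$. We apply Cauchy's
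inequality $n$ times, each time reducing the radius by $L/n$. For $|t|\leq T$, we
get
\[
\sup_{\Delta_R}|\Psi_n(t)|\leq\frac{T^n}{n!}\Big(\frac{C_0n}{L}+C_1\Big)^n
\sup_{\Delta_{R+L}}|\Psi_0|
\leq\Big(\frac{eC_0T}{L}\Big)^ne^{C_1L/C_0}\sup_{\Delta_{R+L}}|\Psi_0|.
\]
Here $C_0$ depends only on the $M^i$, and $C_1$ bounds $B$ on
$\{|t|\leq T\}\times\Delta_{R+L}$. With $L=2eC_0T$, the series $\sum\Psi_n$
converges on $\{|t|\leq T\}\times\Delta_R$. As $T$ and $R$ are arbitrary, its sum is
an entire solution, and it equals $\Psi$ by uniqueness.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Birkhoff} G. D. Birkhoff, D\'emonstration d'un th\'eor\`eme \'el\'ementaire
sur les fonctions enti\`eres, C. R. Acad. Sci. Paris 189 (1929).
\bibitem{BP} J. Bourgain and N. Pavlovi\'c, Ill-posedness of the Navier-Stokes
equations in a critical space in 3D, J. Funct. Anal. 255 (2008).
\bibitem{Burnett} G. A. Burnett, The high-frequency limit in general relativity,
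J. Math. Phys. 30 (1989).
\bibitem{CDS} R. Carles, E. Dumas and C. Sparber, Multiphase weakly nonlinear
geometric optics for Schr\"odinger equations, SIAM J. Math. Anal. 42 (2010).
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., The Euler equations as a
differential inclusion, Ann. of Math. 170 (2009).
\bibitem{EM} D. M. Eardley and V. Moncrief, The global existence of
Yang-Mills-Higgs fields in 4-dimensional Minkowski space, I and II, Comm. Math.
Phys. 83 (1982).
\bibitem{Gerard} P. G\'erard, Microlocal defect measures, Comm. Partial
Differential Equations 16 (1991).
\bibitem{GW} S. R. Green and R. M. Wald, New framework for analyzing the effects of
small scale inhomogeneities in cosmology, Phys. Rev. D 83 (2011).
\bibitem{GT} A. Guerra and R. Teixeira da Costa, Oscillations in wave map systems
and homogenization of the Einstein equations in symmetry, arXiv:2107.00942.
\bibitem{HL0} C. Huneau and J. Luk, High-frequency backreaction for the Einstein
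equations under polarized $\mathbb U(1)$-symmetry, Duke Math. J. 167 (2018).
\bibitem{HL1} C. Huneau and J. Luk, Trilinear compensated compactness and Burnett's
conjecture in general relativity, arXiv:1907.10743.
\bibitem{HL2} C. Huneau and J. Luk, Burnett's conjecture in generalized wave
coordinates, arXiv:2403.03470.
\bibitem{HL3} C. Huneau and J. Luk, High-frequency solutions to the Einstein
equations, Class. Quantum Grav. 41 (2024), 143002.
\bibitem{Jeanne} P.-Y. Jeanne, Optique g\'eom\'etrique pour des syst\`emes
semi-lin\'eaires avec invariance de jauge, M\'em. Soc. Math. Fr. 90 (2002).
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch, Coherent nonlinear waves and
the Wiener algebra, Ann. Inst. Fourier 44 (1994).
\bibitem{LR} J. Luk and I. Rodnianski, High-frequency limits and null dust shell
solutions to the Einstein equations, arXiv preprint (2020).
\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, Ann. of Math. 60 (1954).
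\bibitem{Novikov} R. G. Novikov, An inversion formula for the attenuated X-ray
transformation, Ark. Mat. 40 (2002).
\bibitem{Salvi} T. Salvi, Multiphase high-frequency solutions to
Klein-Gordon-Maxwell equations in Lorenz gauge in the (3+1) Minkowski spacetime,
arXiv preprint (2024).
\bibitem{Tartar} L. Tartar, H-measures, a new approach for studying homogenisation,
oscillations and concentration effects in partial differential equations, Proc.
Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem{Touati} A. Touati, The reverse Burnett conjecture for null dusts, arXiv
preprint (2024).
\bibitem{Whittaker} E. T. Whittaker, On the partial differential equations of
mathematical physics, Math. Ann. 57 (1903).
\bibitem{Wong} S. K. Wong, Field and particle equations for the classical
Yang-Mills field and particles with isotopic spin, Nuovo Cimento A 65 (1970).
\end{thebibliography}

\end{document}
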